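\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\F}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\kk}{\Bbbk}
\newcommand{\T}{\mathsf T}
\newcommand{\sP}{\mathsf P}
\newcommand{\pp}{\mathsf p}
\newcommand{\sW}{\mathsf W}
\newcommand{\sS}{\mathsf S}
\newcommand{\sU}{\mathsf U}
\newcommand{\sG}{\mathsf G}
\newcommand{\sR}{\mathsf R}
\newcommand{\bS}{\mathbb S}
\newcommand{\ii}{\mathrm i}
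\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\ls}[1]{(\!(#1)\!)}

\title[A decomposition theorem for instanton moduli]{A decomposition theorem for the Gromov-Witten theory of instanton moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue, in all genera, of the crepant resolution conjecture for the Gieseker-Uhlenbeck map $\M(r,n)\to\M_0(r,n)$, whose target is in general not an orbifold. At the value $Q=1$ of the Novikov variable, the genus $g$, $k$-point equivariant Gromov-Witten classes of $\M(r,n)$ have a pole of order exactly $(r-1)n(2g-2+k)$. The leading coefficient is the orbifold theory of $\Sym^n(\CC^2)$, twisted by the Hodge bundle and the bundle of $r$-differentials of admissible covers.

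After a renormalization, the whole cohomological field theory has a limit at $Q=1$, and the limit splits according to the decomposition theorem. Each summand is the tensor product of a twisted symmetric product with a new semisimple theory on the intersection cohomology of an Uhlenbeck space. The limit and the divisor operator determine all Gromov-Witten classes of $\M(r,n)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

{\large\part{Introduction}}

The crepant resolution conjecture predicts that the Gromov-Witten theory of a resolution, continued to a special value of the Novikov variable, becomes the theory of the orbifold that it resolves. For $\Hilb^n(\CC^2)\to\Sym^n(\CC^2)$ this is known in genus $0$ by \cite{BG} and in all genera by \cite{PT}. Most Nakajima varieties resolve singularities that are not orbifolds. There is then no theory of the singular space to compare with, and the invariants of the resolution typically have a pole at the special value.

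The instanton moduli spaces $\M(r,n)$, which resolve the Uhlenbeck spaces, are the basic example. Their genus $0$ theory is computed in \cite{MO}, and their genus $1$ invariants with a divisor insertion in \cite{TY}. Here we find what replaces the crepant resolution conjecture for them, and prove it in every genus, at the level of classes on $\Mbar_{g,k}$.

\section{Instanton moduli}
This section collects the known facts about the target that we use.

\subsection{Framed sheaves}
We follow the conventions of \cite{TY}. The space $\M(r,n)$ of framed torsion-free sheaves on $\mathbb P^2$ of rank $r$ and charge $c_2=n$ is smooth and symplectic, of dimension $2rn$. The torus $\T=(\CC^*)^2\times\mathsf A$ acts with isolated fixed points. Its equivariant parameters are $\epsilon_1,\epsilon_2$ and the framing parameters $a_1,\dots,a_r$. Put
\[
h=\epsilon_1+\epsilon_2,\qquad p=\epsilon_1\epsilon_2,\qquad \delta=(r-1)n,\qquad K=\CC(\epsilon_1,\epsilon_2,a_1,\dots,a_r).
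\]
Tangent weights come in pairs $w,h-w$. Let $\cH_n$ be the localized equivariant cohomology, with Poincar\'e pairing $\eta$, unit $1_n$ and tautological divisor $H$.

The framing torus $\mathsf A$ preserves the symplectic form. Its fixed components are
\[
F_{\mathbf N}=\prod_{\alpha=1}^r\Hilb^{N_\alpha}(\CC^2),\qquad N_1+\dots+N_r=n.
\]
They have dimension $2n$. At a $\T$-fixed point of $F_{\mathbf N}$, the class $H$ is $\sum a_\alpha N_\alpha$ plus a linear form in $\epsilon_1,\epsilon_2$. \emph{We assume $r\ge2$ unless we say otherwise.}

\subsection{Gieseker-Uhlenbeck map}\label{sec:GU}
The map $\M(r,n)\to\M_0(r,n)$ is a projective semismall resolution of an affine cone. For $l\geq1$, Baranovsky \cite{Bar} defines operators $\sP_l,\sP_l^*$ on the non-localized cohomology $\bigoplus_nH_\T^*(\M(r,n))$. They satisfy the Heisenberg relations, with $[\sP_l^*,\sP_l]=rl$. The operator $\sP_l$ raises the charge by $l$ and the complex degree by $rl-1$, and $\sP_l^*$ lowers them by the same amounts.

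Let $\sW_n\subset\cH_n$ be the common kernel of the $\sP_l^*$. It contains $1_n$ for degree reasons. Let $\Lambda_m$ be the span of the monomials $\sP_\mu=\prod_i\sP_{\mu_i}$ for $\mu\vdash m$. Then
\begin{equation}\label{eq:BBD}
\cH_n=\bigoplus_{m=0}^n\sW_{n-m}\otimes\Lambda_m,\qquad \sW_n=IH_\T^*(\M_0(r,n))_{\mathrm{loc}}.
\end{equation}
This is the decomposition theorem for the Gieseker-Uhlenbeck map, and $\sW=\bigoplus\sW_n$ is the Verma module of the $W$-algebra of $\mathfrak{sl}_r$, see \cite{BFN}. Write $\Pi_m$ for the projection to the $m$-th summand of \eqref{eq:BBD}.

\subsection{Fock space}\label{sec:Fock}
We use the stable envelope of \cite[Theorem 3.3.4]{MO} for the chamber $a_1>\dots>a_r$ and the polarization $\varepsilon_{\mathbf N}=\prod_\alpha\prod_{\beta\neq\alpha}(a_\beta-a_\alpha)^{N_\alpha}$. If a class $x$ on $F_{\mathbf N}$ does not involve $a$, then the restriction of $\Stab(x)$ to the $\mathsf A$-fixed locus has degree at most $\delta$ in $a$. Its part of degree $\delta$ is $\varepsilon_{\mathbf N}x$ on $F_{\mathbf N}$, and is zero on the other components.

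Together with Nakajima's basis, $\Stab$ identifies $\cH_n$ with $\F_n\otimes K$, where $\F_n$ is the charge $n$ part of
\[
\F=\CC[\pp_l^\alpha:\ l\ge1,\ 1\le\alpha\le r].
\]
The unit of $\Hilb^N(\CC^2)$ is $\pp_1^N/N!$. Matrices are written in the monomial basis of $\F_n$ unless we say otherwise. The subspaces of $\F_n$ attached to the components $F_{\mathbf N}$ are called \emph{blocks}.

For an $r\times r$ matrix $M$, put
\[
\widehat M=\sum_{l\geq1}\sum_{\alpha,\beta}l\,M_{\alpha\beta}\,\pp_l^\alpha\frac{\partial}{\partial\pp_l^\beta}.
\]
Let $J$ be the matrix with all entries $1$. By \cite[Chapter 12]{MO}, with a suitable choice of signs, which we now fix,
\[
\sP_l=\sum_\alpha\pp_l^\alpha,\qquad \sP_l^*=l\sum_\alpha\frac{\partial}{\partial\pp_l^\alpha}.
\]
Thus $\sW$ is the ring of polynomials in the differences $\pp_l^\alpha-\pp_l^\beta$, and $\widehat J=\sum_l\sP_l\sP_l^*$ acts on $\sW_{n-m}\otimes\Lambda_m$ by $rm$.

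Let $q$ be the Novikov variable and $Q=(-1)^rq$. By \cite[Chapter 14 and Section 15.1]{MO},
\begin{equation}\label{eq:divisor}
H\star=H\cup{}-h\sum_{l\ge1}\frac{lQ^l}{1-Q^l}\,\sP_l\sP_l^*,\qquad H\cup=\sum_\alpha a_\alpha N_\alpha+H'.
\end{equation}
Here $H'$ does not depend on $a$, and its block-diagonal part is the sum of the classical divisor operators of the Hilbert schemes. For $r=1$, the first formula holds after adding the scalar $hnQ/(1-Q)$.

\subsection{Shift operators}\label{sec:qKZ}
For $1\le j\le r$, let $\sigma_j$ be the cocharacter of $\mathsf A$ that scales the first $j$ framing lines. Put
\[
\partial_j=\sum_{\alpha\le j}\frac{\partial}{\partial a_\alpha},\qquad \zeta_j=N_1+\dots+N_j,\qquad \mathbf R_j=\Stab_-^{-1}\Stab_+,
\]
where $\Stab_\pm$ are the two stable envelopes of $\sigma_j$. The matrix $\mathbf R_j$ is rational in $a$ and commutes with all $\sP_l,\sP_l^*$. By \cite[Chapter 12]{MO},
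\begin{equation}\label{eq:rmatrix}
\mathbf R_j=1-h\sum_{\alpha\le j<\beta}\frac{\widehat{\mathbf r}_{\alpha\beta}}{a_\alpha-a_\beta}+\cdots,\qquad
\mathbf r_{\alpha\beta}=E_{\alpha\alpha}+E_{\beta\beta}-E_{\alpha\beta}-E_{\beta\alpha},
\end{equation}
where the $E_{\alpha\beta}$ are matrix units and the omitted terms have degree at most $-2$ in $a$. By \cite[Sections 1.4 and 9.3]{MO}, the qKZ operator
\begin{equation}\label{eq:qKZ}
\bS_j=\mathbf R_j^{-1}Q^{-\zeta_j}e^{z\partial_j}
\end{equation}
commutes with $zQ\partial_Q-H\star$.

\section{Results}
The main result lifts \eqref{eq:BBD} to a decomposition of cohomological field theories (CohFTs). We extend the ground field when convenient.

\subsection{Gromov-Witten theory}\label{sec:GW}
For $2g-2+k>0$, virtual localization defines the classes
\[
\Omega_{g,k}(x_1,\dots,x_k)=\sum_{d\ge0}q^d\,\mathrm{st}_*\Big(\prod_iev_i^*x_i\cap[\Mbar_{g,k}(\M(r,n),d)]^{\mathrm{vir}}\Big)
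\]
on $\Mbar_{g,k}$. We write $\Omega^{r,n}$ when the target matters. The following preliminary fact gives a meaning to their behaviour at $Q=1$.

\begin{proposition}\label{prop:rational}
The classes $\Omega_{g,k}$ are defined over $K(Q)$.
\end{proposition}

We use the Givental-Teleman classification in the following form. Let $Y(z)$ be a square matrix of power series whose columns satisfy $\eta(Y_i(z),Y_j(-z))=\delta_{ij}$. Let $\nu_i(z)$ be power series with $\nu_i(0)\neq0$, and write $\nu_i(z)=\nu_i(0)\exp(-\sum_{l\geq1} w_{i,l}z^l)$. Define $\Omega[Y,\nu]$ as the usual sum over stable graphs, whose vertices are labelled by columns of $Y$, with the factors
\begin{equation}\label{eq:graph}
\begin{aligned}
&\nu_i(0)^{2-2g_v-k_v}\exp\Big(\sum_lw_{i,l}\kappa_l\Big)&&\text{at a vertex $v$ with label $i$},\\
&\big(Y(\psi)^{-1}x\big)_i&&\text{at a leg of $v$ with insertion $x$},\\
&\frac{\delta_{ij}-\big(Y(\psi)^{-1}Y(-\psi')\big)_{ij}}{\psi+\psi'}&&\text{at an edge joining labels $i$ and $j$}.
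\end{aligned}
\end{equation}
This is a semisimple CohFT. If $Y\nu$ does not depend on $z$, then $Y\nu$ is a flat unit. The construction respects direct sums and tensor products, and it is unchanged by a signed permutation of the pairs $(Y_i,\nu_i)$.

Every semisimple CohFT with flat unit $1$ equals $\Omega[Y,Y^{-1}1]$ for some $Y$, see \cite{Te,PPZ}. We call $Y$ its \emph{frame}. The columns are $Y_i=\sR(z)f_i$, where $\sR$ is the $\sR$-matrix and the $f_i$ are the normalized idempotents. The theory $\Omega$ is semisimple, because it is so at $Q=0$. From now on $Y$ is its frame, $\nu=Y^{-1}1_n$, and $\rho=\diag(\rho_i)$ is the matrix of eigenvalues of $H\star$.

\subsection{Twisted symmetric products}
Let $r\geq1$, and let $\mu^1,\dots,\mu^k$ be partitions of $m$. Consider the moduli space of admissible covers of degree $m$, possibly disconnected, of $k$-pointed genus $g$ curves, with profiles $\mu^i$ and no other branching. We treat it as a space of twisted stable maps to $BS_m$. Its map $\mathrm{st}$ to $\Mbar_{g,k}$ has the Hurwitz number as degree. Let $\pi$ be the universal covering curve, on which all points over the markings are marked. Let $\CC_w$ be a line of weight $w$, and put
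\[
\mathcal N_r=R\pi_*\cO\otimes(\CC_{\epsilon_1}+\CC_{\epsilon_2}-\CC_h)+R\pi_*\big(\omega_{\log}^{1-r}\big)\otimes\CC_{rh}.
\]
For $r\ge2$, the bundle $-R\pi_*(\omega_{\log}^{1-r})$ is dual to the bundle of $r$-differentials on the cover with poles of order less than $r$ at the markings. Define a theory on $\Lambda_m$ by
\begin{equation}\label{eq:S}
\sS^{r,m}_{g,k}(I_{\mu^1},\dots,I_{\mu^k})=(-1)^{(r-1)m(g-1)}\,\mathrm{st}_*\frac1{e(\mathcal N_r)},
\qquad I_\mu=\frac{(-\ii)^{m-\ell(\mu)}}{r^{\ell(\mu)}\,\mathfrak z(\mu)}\,\sP_\mu .
\end{equation}
Here $\ii=\sqrt{-1}$ and $\mathfrak z(\mu)=|\mathrm{Aut}(\mu)|\prod\mu_i$. For $r=1$ this is the orbifold Gromov-Witten theory of $\Sym^m(\CC^2)$.

\subsection{Decomposition}
Put $Q=e^t$. By \eqref{eq:divisor}, $tH\star=h\widehat J+O(t)$. So every $t\rho_i$ tends to $rhm_i$ as $t\to0$, for an integer $0\le m_i\le n$. We call $m_i$ the \emph{defect} of the $i$-th idempotent. Define the renormalized theory
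\[
\Omega^{\mathrm{ren}}=\Omega[Y,\nu^{\mathrm{ren}}],\qquad \nu_i^{\mathrm{ren}}=(1-Q)^{-(r-1)m_i}\nu_i .
\]
In other words, we keep the $\sR$-matrix and rescale the genus parameter separately for each defect.

\begin{theorem}[Decomposition]\label{thm:main}
For every $r\ge2$ and $n\ge0$ there is a semisimple CohFT $\sU^{r,n}$ on $IH^*_\T(\M_0(r,n))_{\mathrm{loc}}$, with pairing $\eta$ and flat unit $1_n$, such that the following holds. The renormalized theory of $\M(r,n)$ is regular at $Q=1$, and under \eqref{eq:BBD}
\[
\Omega^{\mathrm{ren}}\big|_{Q=1}=\bigoplus_{m=0}^n\sU^{r,n-m}\otimes\sS^{r,m}.
\]
\end{theorem}

We regard $\sU^{r,n}$ as the Gromov-Witten theory of the Uhlenbeck space. Its frame is constructed explicitly in Section \ref{sec:frame1}. When $(r,n)=(2,1)$, the Uhlenbeck space is a hypersurface, and $\sU^{2,1}$ is its theory of constant maps (Example \ref{ex:A1}).

The summand $m=n$ can be seen without any renormalization of individual idempotents.

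\begin{theorem}[Leading singularity]\label{thm:pole}
For all $r\geq2$, $n\geq1$ and $2g-2+k>0$, the tensor $\Omega_{g,k}$ has a pole of order exactly $(r-1)n(2g-2+k)$ at $Q=1$, and
\[
\lim_{Q\to1}(1-Q)^{(r-1)n(2g-2+k)}\,\Omega_{g,k}(x_1,\dots,x_k)=\sS^{r,n}_{g,k}(\Pi_nx_1,\dots,\Pi_nx_k).
\]
\end{theorem}

\subsection{Reconstruction}
No information is lost in the limit. There is a unique series $\sG=1+\sum_{l\ge1}t^l\sG_l$, with coefficients rational in $z$, such that
\begin{equation}\label{eq:G}
zt\partial_t\sG+\sG\,h\widehat J=(tH\star)\,\sG .
\end{equation}
Thus $\sG\,t^{h\widehat J/z}$ solves the quantum differential equation near $Q=1$. We expand the $\sG_l$ at $z=0$ when needed.

\begin{theorem}[All orders]\label{thm:all}
The frame $Y$ is an invertible power series in $t$ and $z$. Its value $Y|_{t=0}$ is the direct sum of the tensor products of the frames of $\sU^{r,n-m}$ with the matrices \eqref{eq:YS}. It is the only power series for which
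\[
\sG\cdot Y|_{t=0}=Ye^{u/z}
\]
with a diagonal matrix $u=O(t)$ independent of $z$. Hence the theories $\sU$ and $\sS$, together with $H\star$, determine all $\Omega_{g,k}$.
\end{theorem}

\subsection{Related work}
The rank one case is the theorem of Pandharipande and Tseng:
\begin{equation}\label{eq:PT}
\text{$\Omega^{1,m}$ is rational in $Q$, regular at $Q=1$, and }\ \Omega^{1,m}\big|_{Q=1}=\sS^{1,m}.
\end{equation}
See \cite[Theorems 4 and 5]{PT}, where the correspondence is proved as an equality of CohFTs, and also \cite[Section 9]{N} for rationality of the classes. Our proof uses \eqref{eq:PT} and does not reprove it.

Li and Qin \cite{LQ} studied genus $0$ invariants of Gieseker-Uhlenbeck maps with the crepant resolution conjecture as motivation. McBreen and Proudfoot \cite{MP} proposed that the intersection cohomology of a symplectic singularity arises from the quantum cohomology of a resolution at $Q=1$. Proch\'azka and Watanabe \cite{PW} observed that the Bethe roots for $H\star$ separate as $Q\to1$ into finite roots, belonging to the $W$-algebra, and divergent roots, belonging to the Heisenberg algebra. In string theory, the singular point of the instanton sigma model is expected to be governed by a symmetric product of long strings with a linear dilaton \cite{SW,Eb}. Theorem \ref{thm:pole} can be read as a topological version of that picture, with $\omega_{\log}^{1-r}$ in the role of the dilaton.

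\subsection{Strategy of proof}
Let $\kk$ be an algebraic closure of $\CC(\epsilon_1,\epsilon_2,\bar a_1,\dots,\bar a_r)$. Embed $K$ in $\kk\ls s$ by
\[
a_\alpha=\bar a_\alpha/s,\qquad\text{and put}\quad A=\diag(\bar a_1,\dots,\bar a_r).
\]
The line $s=0$ is the large framing limit of \cite{TY}. There the frame is a product of frames of Hilbert schemes. We want the frame on the line $t=0$. The two limits do not commute, so we blow up the origin of the $(s,t)$-plane and move along the exceptional curve, with coordinates
\[
b=t/s,\qquad c=s/t=1/b.
\]

The logarithm of \eqref{eq:qKZ} gives a differential equation in $s$. It shows that $Y$ is regular at the corner $t=c=0$. On the exceptional curve the equation is the second quantization of an $r\times r$ system, which is solved by a one-dimensional integral. This carries $Y$ to the corner $s=b=0$, where one critical point of the integral goes to infinity and produces the factor $\sS^{r,m}$. The frame turns out to have no pole at $Q=1$. All poles come from zeros of $\nu$, which we find by a degree argument.

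\begin{remark}
We do not treat the singularities at other roots of unity. We also do not construct $\sU^{r,n}$ from a moduli space of maps to $\M_0(r,n)$.
\end{remark}

{\large\part{The large framing limit}}

\section{Frames}

\subsection{The frame of $\M(r,n)$}
Let $\mathrm B_l$ denote the Bernoulli numbers and $\mathrm B_l(x)$ the Bernoulli polynomials. Put
\[
\gamma(x)=\exp\Big(-\sum_{l\ge1}\frac{\mathrm B_{2l}}{2l(2l-1)}x^{2l-1}\Big).
\]
The divisor equation and Mumford's formula give, for all $r\geq 1$,
\begin{equation}\label{eq:QDE}
zQ\partial_QY+Y\rho=(H\star)Y,\qquad Y_i\big|_{Q=0}=\phi_i\prod_w\sqrt w\,\gamma(z/w),
\end{equation}
see \cite{G,PT}. Here $i$ is a $\T$-fixed point, $\phi_i$ is the classical idempotent supported at $i$, and $w$ runs over the tangent weights at $i$.

\subsection{Two algebraic lemmas}

\begin{lemma}\label{lem:extract}
Let $\Theta$ be a semisimple CohFT with flat unit, defined over a field $\mathbb F$.
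\begin{enumerate}
\item Its frame is defined over the finite Galois extension of $\mathbb F$ generated by the coordinates of the $f_i$. The Galois group acts by signed permutations of the columns.
\item Let $\cO$ be a power series ring over $\kk$. Suppose that $\Theta$, its unit, its pairing and the inverse pairing are defined over $\cO$, and that the algebra at the closed point is semisimple. Then the frame is invertible over $\cO\ps z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Theta=\Omega[X,\xi]$ and fix $l$. For large $g$, the classes $\psi_1,\psi_2,\kappa_1,\kappa_2,\dots$ satisfy no relation in $H^{\le2l}(\M_{g,2})$ by \cite{Lo}. Only the trivial graph contributes on $\M_{g,2}$. So there is a $\mathbb Q$-linear form on $H^*(\Mbar_{g,2})$, the coefficient of $\psi_1^l$, whose value on $\Theta_{g,2}(x,f_i)$ is
\[
\xi_i(0)^{-2g}\,[z^l]\big(X(z)^{-1}x\big)_i,\qquad \xi_i(0)=\eta(1,f_i).
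\]
This proves (1). In (2), Hensel's lemma shows that the $f_i$ form a basis over $\cO$ and that the $\xi_i(0)$ are units. The same formula then applies.
\end{proof}

\begin{lemma}[Birkhoff factorization]\label{lem:Birkhoff}
Let $\mathbb F$ be a field of characteristic $0$. Let $X$ be an invertible matrix over $\mathbb F\ps{x,z}$, let $u$ be a diagonal matrix over $x\mathbb F\ps x$, and put $Z=Xe^{u/z}$.
\begin{enumerate}
\item Each column of $Z$ determines the corresponding column of $X$.
\item Let $\cO\subset\mathbb F$ be a $\mathbb Q$-subalgebra. If $Z$ is defined over $\cO\ls z\ps x$ and $X|_{x=0}$ is invertible over $\cO\ps z$, then $X$ and $u$ are defined over $\cO$.
\end{enumerate}
\end{lemma}

\begin{proof}
Some coordinate of the column $X_i$ is a unit. So $X_ie^{u_i/z}=X_i'e^{u_i'/z}$ implies that $e^{(u_i-u'_i)/z}$ contains no negative power of $z$. Then $u_i=u_i'$, which proves (1).

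Write $X=\sum x^lX^{(l)}$ and $u=\sum x^lu^{(l)}$. The $x^l$-coefficient of $(X^{(0)})^{-1}Z$ is $(X^{(0)})^{-1}X^{(l)}+u^{(l)}/z$, plus an expression in the earlier coefficients. Its polar part gives $u^{(l)}$ and its regular part gives $X^{(l)}$. This proves (2) by induction.
\end{proof}

\subsection{The frame of the twisted symmetric product}
For $r\geq1$ and $\lambda\vdash m$, let $\chi^\lambda$ be the irreducible character of $S_m$. Define
\begin{equation}\label{eq:YS}
Y^{\sS,r}_\lambda=\ii^{(r-1)m}\sum_{\mu\vdash m}\chi^\lambda(\mu)\,I_\mu\prod_{i=1}^{\ell(\mu)}\sqrt{rp}\;\gamma_r(z/\mu_i),
\end{equation}
\[
\gamma_r(z)=\frac{\gamma(z/\epsilon_1)\gamma(z/\epsilon_2)\gamma(z/rh)}{\gamma(z/h)},\qquad
\mathsf v_m(z)=\frac{I_{(1^m)}}{\prod_{j=1}^{r-1}(rh-jz)^m}.
\]

\begin{lemma}\label{lem:S}
We have $\sS^{r,m}=\Omega[Y^{\sS,r},\nu^{\sS}]$, where $\nu^\sS=(Y^{\sS,r})^{-1}\mathsf v_m$.
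\end{lemma}

\begin{proof}
First drop the sign in \eqref{eq:S} and replace $\omega_{\log}^{1-r}$ by $\cO$. This gives the theory of $BS_m$ twisted by the inverse Euler class of the permutation representation tensored with $\CC_{\epsilon_1}+\CC_{\epsilon_2}+\CC_{rh}-\CC_h$. It has flat unit $I_{(1^m)}$. The $I_\mu$ are orthogonal, and $I_\mu$ has square $1/(\mathfrak z(\mu)(rp)^{\ell(\mu)})$. By the Riemann-Hurwitz and Burnside formulas, the normalized idempotents are $\sum_\mu\chi^\lambda(\mu)(rp)^{\ell(\mu)/2}I_\mu$. The unit has a nonzero coefficient along each of them.

By orbifold quantum Riemann-Roch \cite{Ts}, the $\sR$-matrix is diagonal in the basis $I_\mu$. A cycle of length $e$ has eigenvalues $\exp(2\pi\ii j/e)$ in the permutation representation, and $\sum_{j=0}^{e-1}\mathrm B_{l+1}(j/e)=e^{-l}\mathrm B_{l+1}$. So this cycle and a line $\CC_w$ contribute $\gamma(z/ew)$. Thus $\sR$ acts on $I_\mu$ by $\prod_i\gamma_r(z/\mu_i)$.

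Restoring the sign multiplies the pairing by $(-1)^{(r-1)m}$ and the frame by $\ii^{(r-1)m}$. This gives \eqref{eq:YS}.

It remains to restore $\omega_{\log}^{1-r}$. The sheaf $\omega_{\log}$ of the cover is pulled back from the base curve, so the $\kappa$ classes of the cover are $m\kappa_l$. By Grothendieck-Riemann-Roch \cite{Ch},
\[
\mathrm{ch}_l\big(R\pi_*\omega_{\log}^{1-r}-R\pi_*\cO\big)=\frac{\mathrm B_{l+1}(1-r)-\mathrm B_{l+1}(0)}{(l+1)!}\,m\kappa_l=-\frac{m\kappa_l}{l!}\sum_{j=1}^{r-1}(-j)^l .
\]
Hence the theory is multiplied by
\[
(rh)^{(r-1)m(2g-2+k)}\exp\Big(-m\sum_{l\ge1}\frac{\kappa_l}{l}\sum_{j=1}^{r-1}\Big(\frac j{rh}\Big)^l\Big).
\]
This class is multiplicative over the vertices of a stable graph. By \eqref{eq:graph}, its effect is to divide every $\nu_\lambda$ by $\prod_{j}(rh-jz)^m$.
\end{proof}

\section{Regularity at large framing}

The next lemma extends to all genera the index count used in \cite{TY} for four-point genus $0$ invariants.

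\begin{lemma}\label{lem:order}
The classes $s^{\delta(2g-2+k)}\Omega_{g,k}$, evaluated on $\F_n$, are defined over $\kk\ps{s,Q}$.
\end{lemma}

\begin{proof}
Apply virtual $\T$-localization in a fixed degree. Let $f:C\to\M(r,n)$ be a fixed map. Choose a generic $\CC^*\subset\mathsf A$. After a finite cover it acts on $C$, and $E=f^*T_{\M(r,n)}$ is equivariantly self-dual. At every fixed point of $C$, the weight zero part of $E$ has rank $2n$. Write $\chi^0$ for the weight zero part of the Euler characteristic.

On a component of the normalization with genus $g_v$ and trivial action, the weight zero subbundle is self-dual. It has degree $0$, so $\chi^0(E)=2n(1-g_v)$. A component with nontrivial action is a $\mathbb P^1$, on which $\omega(0+\infty)$ is equivariantly trivial. There Serre duality gives
\[
\chi^0(E)=-\chi^0\big(E(-0-\infty)\big)=-\chi^0(E)+4n,
\]
so $\chi^0(E)=2n$. Each node subtracts $2n$. Therefore $\chi^0(C,E)=2n(1-g)$, and the $\mathsf A$-moving part of $\chi(C,E)$ has rank $2\delta(1-g)$.

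Next consider the pointed domain. Its infinitesimal automorphisms of nonzero weight come from components with nontrivial action and a single special point, one from each. Such a component starts a chain of components with nontrivial action. Since $2g-2+k>0$, the chain ends on a component with trivial action, and the smoothing of that last node has nonzero weight. Different starting components give different nodes. So the $\mathsf A$-moving part of deformations minus automorphisms has nonnegative rank.

Every weight with a nonzero framing part has a simple pole at $s=0$, and the other weights do not depend on $s$. The inverse Euler class of the virtual normal bundle is therefore $O(s^{2\delta(1-g)})$. By Section \ref{sec:Fock}, each insertion is $O(s^{-\delta})$.
\end{proof}

The leading terms of $\Stab$ also give
\begin{equation}\label{eq:unit}
s^{-\delta}1_n=\frac{\theta^n}{n!}+O(s),\qquad \theta=\sum_\alpha\frac{\pp_1^\alpha}{\prod_{\beta\ne\alpha}(\bar a_\beta-\bar a_\alpha)}.
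\end{equation}
Let $Y^{\Hilb}_\lambda$ be the columns of the frames of the Hilbert schemes, viewed as polynomials in one set of variables $\pp_l$.

\begin{proposition}\label{prop:s0}
The frame $Y$ is invertible over $\kk\ps{s,Q,z}$. The columns of $Y|_{s=0}$ are
\[
\ii^{\delta}\prod_{\alpha=1}^rY^{\Hilb}_{\lambda^\alpha}(\pp^\alpha),\qquad|\lambda^1|+\dots+|\lambda^r|=n.
\]
\end{proposition}

\begin{proof}
The classes in Lemma \ref{lem:order} form a CohFT with the same pairing and frame as $\Omega$, and with unit \eqref{eq:unit}. By localization and Section \ref{sec:Fock}, $\eta$ tends to $(-1)^\delta$ times the pairing of the $\mathsf A$-fixed locus as $s\to0$. At $s=Q=0$, the algebra is isomorphic to the localized cohomology ring of that locus, so it is semisimple. Lemma \ref{lem:extract}(2) gives the first claim. The second formula in \eqref{eq:QDE} gives the second claim at $Q=0$, for suitable signs of the square roots.

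The operator $sH\star$ is regular at $s=0$, with value $\widehat A$, and the eigenspaces of $\widehat A$ are the blocks. So $Y_i|_{s=0}$ lies in one block, say that of $\mathbf N$, and $\rho_i-\sum a_\alpha N_\alpha$ is regular. Project the first equation of \eqref{eq:QDE} to this block and put $s=0$. By \eqref{eq:divisor}, we obtain
\[
zQ\partial_QY_i+\rho_i'Y_i=MY_i\qquad\text{at }s=0,
\]
where $\rho_i'\in\kk\ps Q$ and $M$ is the sum of the quantum divisor operators of the factors of $F_{\mathbf N}$. The claimed product satisfies an equation of the same form, with the same value at $Q=0$.

For any such solution, $Y_i\exp\big(z^{-1}\int_0^Q(\rho_i'-\rho_i'(0))\,dQ/Q\big)$ is determined by its value at $Q=0$. Indeed, $lz+\rho_i'(0)-M|_{Q=0}$ is invertible over $\kk\ls z$ for $l\ge1$. Lemma \ref{lem:Birkhoff}(1) finishes the proof.
\end{proof}

\section{The equation in the framing parameters}

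Every column of $Y|_{s=0}$ lies in a block. An operator that is scalar on each block, such as $\zeta_j$ or $\widehat A$, thus defines a diagonal matrix indexed by the columns. We use the same symbol for it. On $\kk\ls Q\ps{s,z}$, the derivation $\partial_j$ is $s\sum_{\alpha\le j}\partial/\partial\bar a_\alpha$, so it raises the order in $s$.

\subsection{The difference equation}
The following is a form of the known relation between shift operators and Gamma functions, compare \cite[Section 3]{I}.

\begin{lemma}\label{lem:difference}
There is a diagonal matrix $\tau_j$ over $s\,\kk\ls Q\ps s$ such that, as operators,
\[
\bS_j\circ Y=Y\circ Q^{-\zeta_j}\exp(z\partial_j+\tau_j).
\]
\end{lemma}

\begin{proof}
Drop the index $j$, and use the basis $\phi_i$ at first. Let $\mathsf L=1+O(Q)$ be the series, with coefficients in $K(z)$, for which $\mathsf L\,Q^{H/z}$ solves the quantum differential equation. In this basis $Q^\zeta\mathbf R$ becomes
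\[
\mathsf K=\Stab_+(a+z\sigma)\,Q^\zeta\,\Stab_-(a)^{-1}.
\]
By Section \ref{sec:qKZ}, the Laurent series $\mathsf L(a+z\sigma)^{-1}\mathsf K\,\mathsf L(a)$ intertwines $zQ\partial_Q-H\cup$ with $zQ\partial_Q-H\cup{}-z\zeta$. So the $(i,i')$-entry of its $Q^d$-coefficient vanishes unless $d=\zeta|_i$ and $H|_i=H|_{i'}$. The series therefore equals $Q^\zeta C$, where $C$ is independent of $Q$ and commutes with $\zeta$. Thus
\[
(\Stab_+^{-1}\mathsf L)(a+z\sigma)\,Q^\zeta C=Q^\zeta\,(\Stab_-^{-1}\mathsf L)(a).
\]
Take the part commuting with $\zeta$, divide by $Q^\zeta$, and put $Q=0$. Since $\Stab_\pm$ are triangular,
\[
C=\pm\frac{e(N_-)(a+z\sigma)}{e(N_+)(a)},
\]
where $N_\pm$ are the parts of $\sigma$-weight $\pm1$ of the normal bundle to the $\sigma$-fixed locus.

By Stirling's formula, $G(w)=\sqrt w\,\gamma(z/w)e^{(w-w\log w)/z}$ satisfies $G(w+z)=G(w)/w$. So the shift $a\mapsto a+z\sigma$ multiplies $\prod_wG(w)$ by $\pm C$. By \eqref{eq:QDE},
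\[
\mathsf L\,Q^{H/z}\phi_i\prod_wG(w)=Y_ie^{u_i/z},\qquad u_i=H|_i\log Q+\sum_w(w-w\log w)+O(Q),
\]
with $u_i$ independent of $z$. We conclude that $\bS$ fixes $Y_ie^{u_i/z}$ up to sign. With $\mu=\diag(\pm e^{-\partial u_i})$, this says
\[
\bS\circ Y=Y\circ\mu\exp\Big(\sum_{l\ge1}\frac{z^l}{(l+1)!}\partial^{l-1}(\mu^{-1}\partial\mu)\Big)e^{z\partial}.
\]

Return to the basis of $\F_n$ and put $z=0$. We get $\mu=Y(0)^{-1}\mathbf R^{-1}Q^{-\zeta}Y(0)$. By Proposition \ref{prop:s0}, $\mu$ is invertible over $\kk\ps{s,Q}[Q^{-1}]$ and $\mu\equiv Q^{-\zeta}$ modulo $s$. So the identity can be read over $\kk\ls Q\ps{s,z}$. There we put $\tau=\log(Q^\zeta\mu)$ and use $\exp(z\partial+\tau)=\exp\big(\frac{e^{z\partial}-1}{z\partial}\tau\big)e^{z\partial}$.
\end{proof}

\subsection{Its logarithm}
In the rest of this section $t$ is an indeterminate, except where we substitute $Q=e^t$.

\begin{lemma}\label{lem:log}
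There are a diagonal matrix $D$ independent of $z$, and a series $B=\sum_{l\ge0}s^lB_l$ with $B_l$ defined over $\kk(Q)[t,z]$, such that
\begin{equation}\label{eq:sDE}
zs\partial_sY+YD=\Big(-\frac ts\widehat A+B\Big)Y.
\end{equation}
The series $B$ has the following properties.
\begin{enumerate}
\item The block-diagonal part of $B_0$ is the scalar $h(r-1)n$.
\item After the substitution $Q=e^t$, all $B_l$ are regular at $t=0$. The operator $B|_{t=0}$ on $\F$ commutes with all $\sP_l,\sP_l^*$, and $B_0|_{t=0}=h(rn-\widehat J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\chi(x)=\prod_{e=0}^n(x-Q^{-e})$. Let $P_N(x)$ be the polynomial of degree less than $(n+1)N$ that is congruent to $-et+\log(Q^ex)$ modulo $(x-Q^{-e})^N$ for each $0\le e\le n$. Its coefficients lie in $\CC(Q)[t]$. If an operator $\bS$ is congruent to $Q^{-\zeta_j}$ modulo $s$, then $s$ divides $\chi(\bS)$. So the $s$-adic limit $\log\bS=\lim_NP_N(\bS)$ exists. Lemma \ref{lem:difference} gives
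\begin{equation}\label{eq:logS}
\log\bS_j\circ Y=Y\circ(z\partial_j-t\zeta_j+\tau_j).
\end{equation}

Put $\bar a_{r+1}=a_{r+1}=0$ and $\xi=\bar a_j-\bar a_{j+1}$. Then $[\bS_j,\xi]=zs\,\bS_j$. Since $\chi^{N-1}$ divides $xP_N'(x)-1$, it follows that $[\log\bS_j,\xi]=zs=[z\partial_j,\xi]$. Each $s$-coefficient of $\log\bS_j-z\partial_j$ is therefore a differential operator in $s^{-1}\partial_j$ that commutes with $\xi$, hence a matrix. Thus
\[
\log\bS_j=z\partial_j-t\zeta_j+C_j
\]
for a matrix $C_j=O(s)$ whose $s$-coefficients are defined over $\kk(Q)[t,z]$.

The $Q$-coefficients of $Y$ are algebraic over $K$, so $\sum_j(a_j-a_{j+1})\partial_jY=-s\partial_sY$. Multiply \eqref{eq:logS} by $a_j-a_{j+1}$ and sum over $j$. This gives \eqref{eq:sDE} with $B=\sum_j(a_j-a_{j+1})C_j$.

To first order in $s$, the block-diagonal part of $\log\bS_j+t\zeta_j$ is that of $Q^{\zeta_j}\bS_j-1$. By \eqref{eq:rmatrix}, the block-diagonal part of $B_0$ is thus that of $h\sum_{\alpha<\beta}\widehat{\mathbf r}_{\alpha\beta}=h(rn-\widehat J)$. This proves (1).

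For $Q=e^t$, the polynomial $P_N$ is the remainder of $\log x\in\CC\ps{t,x-1}$ under Weierstrass division by $\chi^N$. So it has coefficients in $\CC\ps t$, and at $t=0$ the operator $\log\bS_j$ is the ordinary logarithm of $\mathbf R_j^{-1}e^{z\partial_j}$. Now (2) follows from Section \ref{sec:qKZ}.
\end{proof}

\begin{lemma}[Recursion]\label{lem:recursion}
Let $\mathbb F\supset\kk$ be a field and $t\in\mathbb F^\times$. Consider an equation of the form \eqref{eq:sDE}, with $B$ defined over $\mathbb F\ps{s,z}$ and with the block-diagonal part of $B_0$ a scalar in $\kk$. Let $(X,D)$ be a solution in which $X=\sum s^lX_l$ is invertible over $\mathbb F\ps{s,z}$ and each column of $X_0$ lies in a block.
\begin{enumerate}
\item The solution is determined by $X_0$.
\item If a $\kk$-subalgebra $\cO\subset\mathbb F$ contains $t$ and the coefficients of $B$ and $X_0^{\pm1}$, then all $t^lX_l$ are defined over $\cO$.
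\end{enumerate}
\end{lemma}

\begin{proof}
Setting $z=0$ in the equation shows that $D=-t\widehat A/s+\sum_{l\ge0}s^lD_l$. Put $V_l=X_0^{-1}X_l$ and $B_l'=X_0^{-1}B_lX_0$. The $s^l$-coefficient of the equation is
\[
lzV_l+t[\widehat A,V_{l+1}]+\sum_{e=0}^lV_eD_{l-e}=\sum_{e=0}^lB'_{l-e}V_e .
\]
For $l=0$, it shows that $D_0$ is the given scalar, and it determines the off-block part of $tV_1$ over $\cO$.

Let $l\geq1$. Suppose that $t^eV_e$ and $t^eD_e$ for $e<l$, and the off-block part of $t^lV_l$, are known and defined over $\cO$. In the block-diagonal part of the equation, the block-diagonal part of $V_l$ cancels between $V_lD_0$ and $B_0'V_l$. So the block-diagonal part of $t^l(lzV_l+D_l)$ is known and defined over $\cO$. Since $D_l$ does not depend on $z$, this determines both summands. The off-block part of the equation then gives the off-block part of $t^{l+1}V_{l+1}$.
\end{proof}

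\subsection{Proof of Proposition \ref{prop:rational}}
Let $\mathbb L\subset\kk\ls Q$ be the field generated over $\kk(Q)$ by the normalized idempotents of $\Hilb^N(\CC^2)$ for $N\le n$. By \eqref{eq:PT} and Lemma \ref{lem:extract}(1), it is a finite Galois extension. By Proposition \ref{prop:s0}, $Y|_{s=0}$ is defined over $\mathbb L$, and the Galois group acts on it by signed permutations of the columns.

Apply Lemma \ref{lem:recursion} with $\mathbb F=\kk\ls Q(t)$ and $\cO=\mathbb L(t)$. Since $Y$ does not involve $t$, it is defined over $\mathbb L\ps{s,z}$. By uniqueness, the Galois group acts on $Y$ by the same signed permutations. So $\Omega$ is defined over $\kk(Q)\ls s$.

Embed the cone $\M_0(r,n)$ equivariantly in a representation $V$ of $\T$ with no zero weight. The spaces of stable maps are proper over $V$, and their virtual dimension does not depend on the degree. So, for homogeneous non-localized insertions, any coordinate of $e(V)\,\Omega_{g,k}$ is a finite sum $\sum_\iota\varphi_\iota(Q)m_\iota$. Here the $m_\iota$ are distinct monomials in the equivariant parameters and $\varphi_\iota\in\CC\ps Q$; compare \cite[Section 9]{N}.

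Each $s$-coefficient of this sum lies in $\kk(Q)$. The fields $\kk(Q)$ and $\CC\ls Q$ are linearly disjoint over $\CC(Q)$. Hence every $\varphi_\iota$ lies in $\CC(Q)$.\qed

\medskip
By Lemma \ref{lem:extract}(1), $Y$ is now defined over a finite Galois extension of $K(Q)$. Two embeddings of this extension in a field containing $K(Q)$ give the same frame up to a signed permutation. We use this below to expand $Y$ at different points.

{\large\part{The point $Q=1$}}
In this Part we always have $Q=e^t$. This embeds $K(Q)$ in the fraction field of $\kk\ps{s,t}$.

\section{The exceptional curve}

\subsection{One instanton}
The following system is solved by an integral of Jordan-Pochhammer type. Put
\[
W(x)=bx-h\sum_\alpha\log(x-\bar a_\alpha).
\]
Its critical points are $x_j=\bar a_j+hc+O(c^2)\in\kk\ps c$ for $1\le j\le r$. Let $\mathbb L'\subset\kk\ls c$ be the finite extension of $\kk(b)$ generated by the $x_j$ and $\sqrt{W''(x_j)}$.

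\begin{lemma}\label{lem:one}
There is an $r\times r$ matrix $y$ over $\mathbb L'\ps z$, of the form $1+O(c)$, with
\begin{equation}\label{eq:one}
z\partial_by+y\diag(x_j)=(A+hJ/b)\,y.
\end{equation}
There is a $\kk(b)$-embedding $\mathbb L'\subset\kk\ls b$ under which $y$ is invertible over $\kk\ps{b,z}$. At $b=0$ one column, say the $j_0$-th, has all entries equal to
\[
\frac1{\sqrt r}\,\frac{\gamma(z/rh)}{\gamma(z/h)},
\]
and the entries of each other column sum to zero.
\end{lemma}

\begin{proof}
For a rational function $\varphi$, define $\langle\varphi\rangle_j=\varphi(x_j)+O(z)$ by the formal saddle point expansion at $x_j$:
\[
\int\varphi\,e^{W/z}dx\sim\sqrt{-2\pi z/W''(x_j)}\;e^{W(x_j)/z}\,\langle\varphi\rangle_j .
\]
Its coefficients are polynomials in $1/W''(x_j)$ and the derivatives of $\varphi$ and $W''$ at $x_j$. Put
\[
y_{\alpha j}=\frac{\sqrt{h/W''(x_j)}}{\gamma(z/h)}\Big\langle\frac1{x-\bar a_\alpha}\Big\rangle_j .
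\]
Integration by parts gives
\begin{equation}\label{eq:parts}
b\langle1\rangle_j=h\sum_\alpha\Big\langle\frac1{x-\bar a_\alpha}\Big\rangle_j .
\end{equation}
Differentiating under the integral and using \eqref{eq:parts}, we get \eqref{eq:one}. At $z=0$ the matrix $y$ is orthogonal, because $W''=h\sum(x-\bar a_\alpha)^{-2}$ and $h\sum(x_j-\bar a_\alpha)^{-1}=b$ for all $j$.

By the formulas of Hankel and Stirling, the saddle point expansion of $\int e^{w/z}w^{-\varrho/z}\,dw/w$ at $w=\varrho$, divided by its leading term, is $\gamma(z/\varrho)$.

Near $c=0$, substitute $w=b(x-\bar a_j)$. Up to a constant, $W$ becomes $w-h\log w+O(c)$. The form $dx/(x-\bar a_\alpha)$ becomes $\delta_{\alpha j}\,dw/w+O(c)$. Hence $y=1+O(c)$, for suitable signs of the square roots.

Near $b=0$, there are $r-1$ critical points in $\kk\ps b$. They reduce to the zeros of $\sum(x-\bar a_\alpha)^{-1}$, which are simple because the $\bar a_\alpha$ are generic. Their columns are regular, and at $b=0$ they sum to zero by \eqref{eq:parts}. For the last critical point, substitute $w=bx$. Then $W$ becomes $w-rh\log w+O(b)$ up to a constant, and $dx/(x-\bar a_\alpha)$ becomes $dw/w+O(b)$. This column is also regular, with the stated value. All critical points and square roots lie in $\kk\ls b$, which gives the embedding. Invertibility follows from orthogonality at $z=0$.
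\end{proof}

For a matrix $y(z)$, let $\Gamma(y)$ be the algebra endomorphism of $\F$ given by
\[
\pp_l^j\longmapsto\sum_\alpha y_{\alpha j}(z/l)\,\pp_l^\alpha .
\]
Because of the factor $l$ in the definition of $\widehat M$,
\begin{equation}\label{eq:second}
z\partial_by+yM'=My\quad\Longrightarrow\quad z\partial_b\Gamma(y)+\Gamma(y)\widehat{M'}=\widehat M\,\Gamma(y).
\end{equation}

\subsection{The frame near the exceptional curve}
By \eqref{eq:divisor} and Lemma \ref{lem:log}(2), the operator
\[
\mathsf M=tH\star{}-\frac ts\widehat A+B-hrn
\]
is a power series in $s,t$, with coefficients polynomial in $z$ and with no constant term. Let $\Phi$ be the unique matrix over $\kk[z^{\pm1}]\ps{s,t}$ with
\[
z(s\partial_s+t\partial_t)\Phi=\mathsf M\Phi,\qquad\Phi|_{s=t=0}=1.
\]
Let $Y^{\mathrm{sym}}$ be the matrix with columns $\ii^\delta\prod_\alpha Y^{\sS,1}_{\lambda^\alpha}(\pp^\alpha)$.

\begin{proposition}\label{prop:exceptional}
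The frame $Y$ is invertible over $\kk\ps{t,c,z}$. There is a diagonal matrix $v$ over $t\,\kk\ps{t,c}$ such that
\begin{equation}\label{eq:factor}
Ye^{v/z}=\Phi\,\Gamma(y)\,Y^{\mathrm{sym}}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:PT} and Lemmas \ref{lem:extract}(2) and \ref{lem:S}, the frames of the Hilbert schemes are invertible over $\kk\ps{t,z}$, with value $Y^{\sS,1}$ at $t=0$. So $\mathbb L$ embeds in $\kk\ls t$. After a signed permutation, $Y|_{s=0}$ is then invertible over $\kk\ps{t,z}$, with value $Y^{\mathrm{sym}}$ at $t=0$. Apply Lemma \ref{lem:recursion}(2) with $\cO=\kk\ps t$. Since $s=tc$, it gives the first claim.

Let $Y^E$ be the value of $Y$ at $t=0$ in the coordinates $(t,c)$. By \eqref{eq:sDE} at $z=0$, the matrix $cD$ is regular in these coordinates. So \eqref{eq:sDE} restricts to
\[
zc\partial_cY^E+Y^ED^E=\big(-\widehat A/c+h(rn-\widehat J)\big)Y^E,\qquad Y^E|_{c=0}=Y^{\mathrm{sym}},
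\]
with $D^E$ diagonal and independent of $z$. By \eqref{eq:one} and \eqref{eq:second}, $\Gamma(y)Y^{\mathrm{sym}}$ solves the same problem, with $hrn-b\sum_jx_jN_j$ in place of $D^E$. Lemma \ref{lem:recursion}(1), with $(c,1)$ in place of $(s,t)$, gives $Y^E=\Gamma(y)Y^{\mathrm{sym}}$.

Now add \eqref{eq:sDE} to $t$ times the first equation of \eqref{eq:QDE}:
\[
z(s\partial_s+t\partial_t)Y+Y(t\rho+D-hrn)=\mathsf MY.
\]
In the coordinates $(t,c)$, the vector field is $t\partial_t$ and $\mathsf M$ is divisible by $t$. Setting $z=0$ shows that $t\rho+D-hrn$ is defined over $t\,\kk\ps{t,c}$. Write it as $t\partial_tv$ with $v=O(t)$. Then both sides of \eqref{eq:factor} solve $zt\partial_tZ=\mathsf MZ$, with the same value at $t=0$. They are therefore equal.
\end{proof}

\section{The frame at $Q=1$}\label{sec:frame1}

\begin{proposition}\label{prop:t0}
The frame $Y$ is invertible over $\kk\ps{s,b,z}\subset\kk\ls s\ps{t,z}$. For each $n$ there is an invertible matrix $Y^\sU(z)$ over $\kk\ps{s,z}$, with columns in $\sW_n$, such that the columns of $Y|_{b=0}$ are the products
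\[
Y^\sU_i\otimes Y^{\sS,r}_\lambda\in\sW_{n-m}\otimes\Lambda_m,\qquad 0\le m\le n,\quad\lambda\vdash m.
\]
Such a column has defect $m$. Every component of $\nu^\sU=(Y^\sU)^{-1}1_n$ is nonzero at $z=0$.
\end{proposition}

\begin{proof}
\noindent{\bf Step 1:} {\it regularity.}
Since $t=s/c$, we can read \eqref{eq:factor} as an identity of power series in $s$ over $\kk\ls c$. Let $\cO=\mathbb L'\cap\kk\ps b$, for the embedding of Lemma \ref{lem:one}. The $s$-coefficients of $\Phi$ are polynomials in $b$, and $\Gamma(y)Y^{\mathrm{sym}}$ is invertible over $\cO\ps z$. By Lemma \ref{lem:Birkhoff}(2), $Y$ and $v$ are defined over $\cO$. The inclusion $\cO\subset\kk\ps b$ now gives the first claim, and \eqref{eq:factor} continues to hold.

\smallskip
\noindent{\bf Step 2:} {\it factorization.}
Put $b=0$. By Lemma \ref{lem:one}, $\Gamma(y)$ sends $\pp_l^j$ into $\sW$ for $j\neq j_0$, and
\[
\pp_l^{j_0}\longmapsto\frac1{\sqrt r}\,\frac{\gamma(z/lrh)}{\gamma(z/lh)}\,\sP_l .
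\]
By \eqref{eq:S} and \eqref{eq:YS}, it therefore sends $\ii^{(r-1)|\lambda|}Y^{\sS,1}_\lambda(\pp^{j_0})$ to $Y^{\sS,r}_\lambda$. Here we take $\sqrt{rp}=\sqrt r\sqrt p$.

At $t=0$ we have $\mathsf M=B-B_0$, which commutes with all $\sP_l,\sP_l^*$ by Lemma \ref{lem:log}(2). The same is true of $\Phi|_{t=0}$. So $\Phi|_{t=0}$ preserves $\sW$ and is linear over the polynomials in the $\sP_l$.

Index the columns of the right side of \eqref{eq:factor} by pairs $(i,\lambda)$, where $\lambda=\lambda^{j_0}$ and $i$ is the tuple of the other partitions. We have shown that, at $b=0$, the column $(i,\emptyset)$ lies in $\sW$. Moreover, the column $(i,\lambda)$ is the product of $Y^{\sS,r}_\lambda$ with the column $(i,\emptyset)$ of charge $n-|\lambda|$. Let $Y^\sU_i$ be the column $(i,\emptyset)$ of $Y|_{b=0}$. Lemma \ref{lem:Birkhoff}(1), in the variable $s$, gives the factorization. The defect is $|\lambda|$ because $tH\star=h\widehat J+O(t)$.

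\smallskip
\noindent{\bf Step 3:} {\it the components of the unit.}
By \eqref{eq:unit}, the value of $s^{-\delta}Y^{-1}1_n$ at $s=b=z=0$ is
\[
Y^{\mathrm{sym}}(0)^{-1}\,\frac1{n!}\Big(\sum_j\xi_j\pp_1^j\Big)^n,\qquad\text{where }\ \sum_j\xi_j\pp_1^j=\Gamma(y)^{-1}\theta.
\]
Since $y$ is orthogonal at $z=0$, the number $\xi_j$ for $j\ne j_0$ is a nonzero multiple of
\[
\sum_\alpha\frac1{(x_j-\bar a_\alpha)\prod_{\beta\neq\alpha}(\bar a_\beta-\bar a_\alpha)}=\frac{(-1)^{r-1}}{\prod_\alpha(x_j-\bar a_\alpha)}\neq0.
\]
Also, $\pp_1^N$ has a nonzero coefficient along every $Y^{\sS,1}_\lambda(0)$ with $\lambda\vdash N$. Hence all components indexed by $(i,\emptyset)$ are nonzero.
\end{proof}

We can now define the theory of the Uhlenbeck space:
\[
\sU^{r,n}=\Omega[Y^\sU,\nu^\sU].
\]
It is a semisimple CohFT on $\sW_n$ with pairing $\eta$ and flat unit $1_n$.

\section{The order of vanishing of the unit}

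Write $tH\star=h\widehat J+\sum_{l\ge1}t^l\mathsf H_l$. Equation \eqref{eq:G} is the recursion
\begin{equation}\label{eq:Grec}
(lz-h\operatorname{ad}\widehat J)\,\sG_l=\sum_{e<l}\mathsf H_{l-e}\sG_e .
\end{equation}
The operator $\widehat J$ is diagonalizable with integer eigenvalues. So for $l\geq1$ the inverse of $lz-h\operatorname{ad}\widehat J$ exists, and it is a polynomial in $\operatorname{ad}\widehat J$ over $\CC(h,z)$.

\begin{proposition}\label{prop:unit}
For $0\le m\le n$,
\[
\Pi_m\sG^{-1}1_n=(-t)^{(r-1)m}\;1_{n-m}\otimes\mathsf v_m(z)+O(t^{(r-1)m+1}).
\]
\end{proposition}

\begin{proof}
\noindent{\bf Step 1:} {\it the order and the direction.}
Let $F_j$ be the $\CC(h,z)$-span of the non-localized classes of complex degree at most $j$. The operators $\sP_l\sP_l^*$ preserve $F_j$, and by \eqref{eq:divisor} each $\mathsf H_l$ sends $F_j$ to $F_{j+1}$. By \eqref{eq:Grec}, $\sG_l$ sends $F_j$ to $F_{j+l}$. So the $t^l$-coefficient of $\sG^{-1}1_n$ lies in $F_l$.

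The Heisenberg algebra acts on non-localized cohomology, so the direct sum in \eqref{eq:BBD} exists there and respects degrees. For $\mu\vdash m$, the monomial $\sP_\mu$ has degree $rm-\ell(\mu)\ge(r-1)m$, with equality only for $\mu=(1^m)$. Hence $\Pi_mF_l=0$ for $l<(r-1)m$, and $\Pi_mF_{(r-1)m}$ is spanned by $\sP_1^m1_{n-m}$. Therefore
\begin{equation}\label{eq:lead}
\Pi_m\sG^{-1}1_n=t^{(r-1)m}\,C_{n,m}\,\sP_1^m1_{n-m}+O(t^{(r-1)m+1}),\qquad C_{n,m}\in\CC(h,z).
\end{equation}

\smallskip
\noindent{\bf Step 2:} {\it the constant.}
Since $C_{n,m}$ does not depend on $s$, we can compute it at $s=0$. We have $tH\star=b\widehat A+h\widehat J+O(sb)$, so $\sG$ is a power series in $s$ and $b$. By \eqref{eq:second}, $\sG|_{s=0}=\Gamma(\mathsf g)$, where $\mathsf g=1+O(b)$ is the $r\times r$ matrix with
\[
zb\partial_b\mathsf g+\mathsf g\,hJ=(bA+hJ)\,\mathsf g .
\]
Let $\mathbf 1$ be the row $(1,\dots,1)$, and write $\mathbf 1\,\mathsf g^{-1}=\sum_lb^l\,\mathbf u_l$. Then $\mathbf u_0=\mathbf 1$ and
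\[
\mathbf u_l\,(rh-lz-hJ)=\mathbf u_{l-1}A .
\]
The row $\mathbf u_lJ$ is a multiple of $\mathbf 1$. By induction, $\mathbf u_l$ is $\mathbf 1$ times a polynomial in $A$ of degree $l$, with leading coefficient $\prod_{j=1}^l(rh-jz)^{-1}$.

View $\theta$ as a column vector. By Lagrange interpolation, $\mathbf 1A^l\theta$ is $0$ for $l<r-1$, and is $(-1)^{r-1}$ for $l=r-1$. In particular $\theta\in\sW_1$. The $\sW_1$-component of $\mathsf g^{-1}\theta$ is thus $\theta+O(b)$, and its $\Lambda_1$-component is
\[
\frac{\mathbf 1\,\mathsf g^{-1}\theta}{r}\,\sP_1=\Big(\frac{(-b)^{r-1}}{r\prod_{j=1}^{r-1}(rh-jz)}+O(b^r)\Big)\sP_1 .
\]
By \eqref{eq:unit}, the value of $s^{-\delta}\,\Pi_m\sG^{-1}1_n$ at $s=0$ is
\[
\Pi_m\frac{(\mathsf g^{-1}\theta)^n}{n!}=(-b)^{(r-1)m}\,\frac{\theta^{n-m}}{(n-m)!}\otimes\mathsf v_m(z)+O(b^{(r-1)m+1}).
\]
By \eqref{eq:lead} and \eqref{eq:unit}, the leading term of the same series is $b^{(r-1)m}C_{n,m}\sP_1^m\theta^{n-m}/(n-m)!$. So $C_{n,m}\sP_1^m=(-1)^{(r-1)m}\mathsf v_m$.
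\end{proof}

\section{Proof of the theorems}

We work over the field $\kk\ls s\supset K$. Setting $t=0$ is then the same as setting $b=0$.

\begin{proof}[Proof of Theorem \ref{thm:all}]
The first two claims are Proposition \ref{prop:t0}. It also shows that $\rho_i-rhm_i/t$ is regular at $t=0$. Let $u_i$ be its primitive vanishing at $t=0$. By \eqref{eq:QDE}, the series $Ye^{u/z}(Y|_{t=0})^{-1}$ solves \eqref{eq:G} and has constant term $1$. So it equals $\sG$. Uniqueness is Lemma \ref{lem:Birkhoff}(1). Finally, $Y$ determines the expansion of $\Omega=\Omega[Y,Y^{-1}1_n]$ at $t=0$, and hence $\Omega$ itself by Proposition \ref{prop:rational}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:all},
\[
\nu=e^{u/z}\,(Y|_{t=0})^{-1}\,\sG^{-1}1_n,\qquad u=O(t).
\]
Since $1-Q=-t+O(t^2)$, Propositions \ref{prop:t0} and \ref{prop:unit} show that $\nu^{\mathrm{ren}}$ is regular at $t=0$, and that
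\[
\nu^{\mathrm{ren}}_{(i,\lambda)}\big|_{t=0}=\nu^\sU_i\,\nu^\sS_\lambda .
\]
Both factors are nonzero at $z=0$. So every factor \eqref{eq:graph} of $\Omega^{\mathrm{ren}}$ is regular at $t=0$, and
\[
\Omega^{\mathrm{ren}}\big|_{t=0}=\bigoplus_{m}\Omega[Y^\sU\otimes Y^{\sS,r},\,\nu^\sU\otimes\nu^\sS]=\bigoplus_m\sU^{r,n-m}\otimes\sS^{r,m}
\]
by Lemma \ref{lem:S}.

Automorphisms over $K\ls t$ preserve defects. So $\Omega^{\mathrm{ren}}$ is defined over $K\ls t$, and $\sU^{r,n}$ is defined over $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pole}]
The numbers $2g_v-2+k_v$ of a stable graph are positive and add up to $2g-2+k$. So the contribution of a labelled graph to $(1-Q)^{(r-1)n(2g-2+k)}\Omega_{g,k}$ is its contribution to $\Omega^{\mathrm{ren}}_{g,k}$, which is regular, times
\[
\prod_v(1-Q)^{(r-1)(n-m_v)(2g_v-2+k_v)}.
\]
Here $m_v$ is the defect of the label of $v$. Only graphs with all $m_v=n$ survive at $Q=1$, and their sum is $\sS^{r,n}_{g,k}\circ\Pi_n^{\otimes k}$. This tensor is not zero: on the insertions $I_{(1^n)}$, its degree $0$ part is a nonzero multiple of the number of \'etale covers.
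\end{proof}

\subsection{Examples}

\begin{example}[A singular quadric]\label{ex:A1}
The space $\M_0(2,1)$ is the product of $\CC^2$ with a quadric cone. Put $a=a_1-a_2$. The virtual tangent space at the origin is
\[
T^{\mathrm{vir}}=\CC_{\epsilon_1}+\CC_{\epsilon_2}+\CC_{h+a}+\CC_h+\CC_{h-a}-\CC_{2h}.
\]
By \eqref{eq:QDE}, $\det\sR$ does not depend on $Q$, and
\[
\det\sR=\gamma(z/\epsilon_1)^2\,\gamma(z/\epsilon_2)^2\,\gamma\big(z/(h+a)\big)\,\gamma\big(z/(h-a)\big).
\]
By Theorem \ref{thm:all}, the $\sR$-matrix of $\sU^{2,1}$ is this determinant divided by $\gamma_2(z)$. Also $\eta(1_1,1_1)=1/e(T^{\mathrm{vir}})$. With $\mathbb E$ the Hodge bundle, Mumford's formula gives
\[
\sU^{2,1}_{g,k}(1_1,\dots,1_1)=\frac{e(\mathbb E^\vee\otimes T^{\mathrm{vir}})}{e(T^{\mathrm{vir}})}.
\]
\end{example}

\begin{example}[Genus one]
As a check, we compute the residue of $\langle H\rangle_1$ at $t=0$. Givental's genus one formula reads
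\[
\langle H\rangle_1=-\frac1{24}\sum_i\partial_t\log\nu_i(0)+\frac12\sum_i(\sR_1)_{ii}\rho_i .
\]
Put $P=\prod_{l\geq1}(1-x^l)^{-1}$ and $L=\log P$, where $x$ records the charge. By \eqref{eq:YS}, the traces of $\sR_1$ on the spaces $\Lambda_m$ have generating series $-\frac1{12}\big(\frac hp+\frac1{rh}-\frac1h\big)PL$. The traces on the spaces $\cH_n$ do not depend on $Q$. By the degree zero calculations of \cite{TY}, their series is $-\frac1{12}P^r\big(\frac{rh}pL+\mathcal C\big)$, where $\mathcal C=\sum_{\alpha<\beta}\mathcal C_{\alpha\beta}$ in the notation there.

Theorem \ref{thm:all} now determines the trace of $\sR_1$ at $t=0$ on every summand of \eqref{eq:BBD}. On the $m$-th summand, $\rho_i$ has residue $rhm$ and $\nu_i(0)$ vanishes to order $(r-1)m$. Summing gives
\[
\sum_nx^n\operatorname*{Res}_{t=0}\langle H\rangle^{\M(r,n)}_1=-\frac{rh}{24}\,P^{r-1}\,x\frac{dP}{dx}\,\Big(\frac hp+\frac{rh}pL+\mathcal C\Big).
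\]
This agrees with the residue of the main formula of \cite{TY}.
\end{example}

\end{document}
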